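\documentclass[reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Stable solutions and dimension shifts]{Stable solutions of fractional semilinear equations\\ and dimension shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R11, 35B65, 35B35, 42B10}
\keywords{Fractional Laplacian, stable solutions, extremal solution, Bochner's relation.}

\begin{document}

\begin{abstract}
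We prove an interior H\"older estimate, independent of the nonlinearity $f\ge0$, for stable solutions of $(-\Delta)^su=f(u)$ in dimensions $d\le\max\{2,10s\}$. For $s\ge 9/10$ this range is optimal, which extends the theorem of Cabr\'e, Figalli, Ros-Oton and Serra to these fractional powers. For radial solutions we find the exact range of dimensions for every $s\in(0,1)$. The proofs use Bochner's relation to split the stability inequality into radial problems in the dimensions $d+2\ell$, together with a gain of regularity that holds in every dimension and needs no convexity of $f$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $0<s<1$, and let $(-\Delta)^s$ be the Fourier multiplier on $\R^d$ with symbol $|2\pi\xi|^{2s}$. It acts on functions for which
\[
\|u\|_{L^1_s}:=\int_{\R^d}\frac{|u(x)|}{(1+|x|)^{d+2s}}\dd x<\infty .
\]
Throughout, $f\in C^2(\R)$ is \emph{non-negative}. A \emph{stable solution} in an open set $\Omega$ is a function $u\in C^2(\Omega)\cap L^1_s$ such that $(-\Delta)^su=f(u)$ in $\Omega$ and
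\begin{equation}\label{stab}
\int_\Omega f'(u)\,\xi^2\dd x\le\big\|(-\Delta)^{s/2}\xi\big\|_2^2\qquad\text{for all }\xi\in C_c^\infty(\Omega).
\end{equation}
Smooth local minimizers of the energy have this property. The basic question is in which dimensions stability gives an a priori bound, whatever $f$ may be. For the Laplacian, Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} proved that the answer is $d\le 9$.

For $d\ge2$ the function $-2s\log|x|$ solves the fractional equation with $f$ a multiple of the exponential. By the sharp Hardy inequality \cite{He}, it violates \eqref{stab} exactly when
\begin{equation}\label{range}
\frac{\Gamma(1+s)\,\Gamma\big(\frac d2\big)}{\Gamma\big(\frac{d-2s}2\big)}>\frac{\Gamma\big(\frac{d+2s}4\big)^2}{\Gamma\big(\frac{d-2s}4\big)^2}.
\end{equation}
This holds for $d\le7$, for $d=8$ and $s>0.282\ldots$, and for $d=9$ and $s>0.632\ldots$; it fails for $d\ge10$. It is expected that \eqref{range} is the correct range for all nonlinearities; see \cite{RO,SP,CSP}. The closest earlier result concerns the half-Laplacian.

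\begin{theoremA}[Cabr\'e and Sanz-Perela \cite{CSP}]
Let $s=\frac12$ and $d\le4$, and let $f$ be convex. Then stable solutions satisfy an interior H\"older estimate in terms of $\|u\|_{L^1_s}$, with constants independent of $f$.
\end{theoremA}

The proof rests on a geometric form of the stability condition which needs the convexity of $f$, and whose analogue for $s\neq\frac12$ is left open in \cite{CSP}.

Further results concern the problem
\begin{equation}\label{gelfand}
(-\Delta)^su=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^d\setminus\Omega,
\end{equation}
where $\Omega$ is smooth and bounded, and $f$ is non-decreasing and superlinear with $f(0)>0$. The minimal solutions $u_\lambda$, $0<\lambda<\lambda^*$, are bounded and stable. They increase to the \emph{extremal solution} $u^*\in L^1(\Omega)$; see \cite{ROS}.

\begin{theoremB}
The extremal solution is bounded in each of the following cases.
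\begin{itemize}
\item[(i)] {\rm(Ros-Oton and Serra \cite{ROS})} $f$ is convex and $d<4s$; or $ff''/(f')^2$ has a limit at infinity and $d<10s$.
\item[(ii)] {\rm(Ros-Oton \cite{RO})} $f(u)=e^u$, the domain is convex and symmetric in each coordinate direction, and \eqref{range} holds.
\item[(iii)] {\rm(Sanz-Perela \cite{SP})} $\Omega$ is a ball and $2\le d<2\big(s+2+\sqrt{2(s+1)}\big)$.
\end{itemize}
\end{theoremB}

To our knowledge, the range \eqref{range} had not been reached for general $f$ and non-radial solutions for any $s<1$. It was open for some values of $s$ even in the radial case.

\subsection{Main results}
We seek the estimate
\begin{equation}\label{holder}
\|u\|_{C^\alpha(\overline{B}_{1/4})}\le C\,\|u\|_{L^1_s},
\end{equation}
with $\alpha>0$ and $C$ depending only on $d$ and $s$.

\begin{theorem}[H\"older estimate]\label{T1}
If $d\le\max\{2,10s\}$, then \eqref{holder} holds for all $f\ge0$ and all stable solutions in $B_1$.
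\end{theorem}

\begin{theorem}[Radial solutions]\label{T2}
Let $d\ge2$. Estimate \eqref{holder} holds for all $f\ge0$ and all radial stable solutions in $B_1$ if and only if \eqref{range} holds.
\end{theorem}

In particular, \emph{for $\frac9{10}\le s<1$, estimate \eqref{holder} holds for all stable solutions if and only if $d\le9$}. For $s=\frac12$, Theorem \ref{T1} removes the convexity assumption from Theorem A and adds dimension $5$.

\begin{corollary}[Extremal solutions]\label{C3}
The extremal solution of \eqref{gelfand} is bounded if $\Omega$ is convex and $d\le\max\{2,10s\}$, or if $\Omega$ is a ball and \eqref{range} holds.
\end{corollary}

\noindent{\sc Remark:} The problem is thus settled for $s\ge\frac9{10}$, and for all $s$ in the radial class. We do not settle it for non-radial solutions when \eqref{range} holds and $d>\max\{2,10s\}$. The remark in \S\ref{allharm} explains the obstruction.

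\subsection{Dimension shifts}
The proofs have two ingredients. The first takes the place of the geometric inequality of \cite{CSP}.

\begin{theorem}[Gain of regularity]\label{T4}
For all $d$ and $s$ there are $\gamma>0$ and $C$ such that $\|u\|_{H^{s+\gamma}(B_{1/4})}\le C\|u\|_{L^1_s}$ for all $f\ge0$ and all stable solutions in $B_1$.
\end{theorem}

The second adapts an idea of Carneiro and Quesada-Herrera \cite{CQ}. In their work on sign uncertainty, Bochner's relation turns a problem on $\R^d$ weighted by a harmonic polynomial of degree $\ell$ into a radial problem on $\R^{d+2\ell}$. The same relation was applied to the fractional Laplacian in \cite{DKK}. We apply it to the quadratic form obtained from \eqref{stab} with $\xi=|x|^{-(d-2s)/2}\,x\cdot\nabla u$, the analogue of the test function of \cite{CFRS,CSP}.

Let $d\ge2$, and put
\[
a=\frac{d-2s}4,\qquad g(z)=\frac{\Gamma(z+s)}{\Gamma(z)},\qquad \Lambda_\ell(z)=g\big(a+\tfrac\ell2+z\big)\,g\big(a+\tfrac\ell2-z\big).
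\]
Note that $\Lambda_\ell$ depends on $d$ and $\ell$ only through $d+2\ell$. For real $\tau$ define, by continuity at $\tau=0$,
\[
P_\ell(\tau)=\Re\Big[\Big(1+\frac{s}{i\tau}\Big)\Lambda_\ell(a-i\tau)\Big]-\Lambda_\ell(i\tau).
\]
For a real $\varrho\in C_c^2(\R^d)$, let $w=x\cdot\nabla(-\Delta)^{-s}\varrho$ and
\[
\QQ(\varrho)=\big\|(-\Delta)^{s/2}\big(|x|^{-2a}w\big)\big\|_2^2-\int_{\R^d}|x|^{-4a}\,w\;x\cdot\nabla\varrho\dd x .
\]
Let $w_\ell(\tau)\in L^2(\mathbb S^{d-1})$ be the projection of $\pi^{-1/2}\int_0^\infty w(r\,\cdot)\,r^{2i\tau}\frac{\mathrm dr}r$ onto the spherical harmonics of degree $\ell$.

\begin{theorem}[Dimension shifts]\label{T5}
We have
\begin{equation}\label{diag}
\QQ(\varrho)=-4^s\sum_{\ell\ge0}\int_\R P_\ell(\tau)\,\|w_\ell(\tau)\|^2\dd\tau .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] If $d\le10s$, then $P_\ell(\tau)>0$ for all $\ell$ and $\tau$.
\item[(ii)] Condition \eqref{range} is equivalent to $P_0(0)>0$. It implies that $d\le9$ and that $P_0(\tau)\ge0$ for all $\tau$.
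\end{itemize}
\end{theorem}

\subsection{Notation}
Points of $\R^{d+1}_+$ are written $X=(x,y)$ with $y>0$, and $\R^d$ is identified with the boundary. We write $B_r(z)$ for balls in $\R^d$ and $B_r^+(z)$ for half-balls in $\R^{d+1}_+$, omitting $z$ when it is $0$. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$ and $s$. We set $N=d+2-2s$, so that $N-2=4a$.

A stable solution in dimension $1$ is also a stable solution in dimension $2$, independent of the second variable: apply \eqref{stab} on each line. We therefore assume $d\ge2$ from now on.

\section{Extensions and potentials}\label{S2}

Let $\mathrm d\nu=\kappa\, y^{1-2s}\dd x\dd y$ and $\LL=y^{2s-1}\operatorname{div}(y^{1-2s}\nabla\,\cdot)$, and let $\|\cdot\|_\nu$ be the norm of $L^2(\nu)$. For a suitable constant $\kappa=\kappa(s)$ the following facts are standard \cite{CS,CSi}.
\begin{itemize}
\item[(E1)] Let $u$ be a solution in $\Omega$ and $\mu=f(u)$. We also regard $\mu$ as a non-negative measure. The Poisson extension $U$ of $u$ satisfies $\LL U=0$ and has flux $\mu$. That is, $\int\nabla U\cdot\nabla\phi\dd\nu=\int\phi\dd\mu$ for $\phi$ compactly supported in $\Omega\times[0,\infty)$.
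\item[(E2)] If $\Xi\in\dot H^1(\nu)$ has trace $\xi$, then
\[
\|(-\Delta)^{s/2}\xi\|_2^2=\|\nabla\Xi\|_\nu^2-\sup_\zeta\Big(\int\nabla\Xi\cdot\nabla\zeta\dd\nu\Big)^2,
\]
where $\zeta\in C_c^\infty(\R^{d+1}_+)$ and $\|\nabla\zeta\|_\nu=1$. Hardy's inequality $\|\Xi/|X|\|_\nu\lesssim\|\nabla\Xi\|_\nu$ holds.
\item[(E3)] The extension of $(-\Delta)^{-s}\varrho$ is the \emph{potential} $c_{d,s}\int|X-z|^{2-N}\varrho(z)\dd z$. Its energy is $c_{d,s}\iint|z-z'|^{2-N}\varrho(z)\varrho(z')\dd z\dd z'$.
\item[(E4)] If $\LL H=0$ in $B_r^+$ with zero flux, then the even extension of $H$ is smooth. On a smaller half-ball, $|\nabla H|$ is bounded by a constant times either of $\|\nabla H\|_{L^2(B_r^+,\nu)}$ and $\|H\|_{L^1(B_r^+,\nu)}$; see \cite{FKS,CSS,STV}.
\end{itemize}
We use the scale-invariant quantities
\[
D(z,r)=r^{2-N}\int_{B_r^+(z)}|\nabla U|^2\dd\nu,\qquad m(z,r)=r^{2-N}\mu(B_r(z)).
\]
Since $f$ is arbitrary, the class of stable solutions is invariant under translations, dilations and multiplication by positive constants. Every estimate below may therefore be rescaled to other balls. Unless stated otherwise, $u$ is a stable solution in a neighborhood of $\overline B_1$, and $D=D(0,1)$.

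\begin{lemma}\label{split}
Let $K=\min\{\sqrt D,\|u\|_{L^1_s}\}$. Let $0\le\chi\le1$ vanish outside $B_{7/8}$ and equal $1$ on $B_r$, and let $U_\chi$ be the potential of $\chi\mu$. Then
\[
\mu(B_{7/8})\lesssim K,\qquad \|\nabla U_\chi\|_\nu^2\lesssim D,\qquad |\nabla(U-U_\chi)|\le C_{r,r'}K\ \text{ on }B_{r'}^+\quad(r'<r).
\]
\end{lemma}

\begin{proof}
For the first bound, test (E1), or the equation itself, with a cutoff function.

Let $\phi$ be a smooth cutoff supported in $\{|X|<1\}$, with $0\le\phi\le1$ and $\phi=1$ on $B_{7/8}$. By (E1) and Hardy's inequality,
\[
\|\nabla U_\chi\|_\nu^2=\int U_\chi\,\chi\dd\mu\le\int\phi\, U_\chi\dd\mu=\int\nabla U\cdot\nabla(\phi U_\chi)\dd\nu\lesssim\sqrt D\,\|\nabla U_\chi\|_\nu .
\]
This is the second bound. The third follows from (E4), because the norms of $U$ and $U_\chi$ in $L^1(B_1^+,\nu)$ are $\lesssim\|u\|_{L^1_s}$.
\end{proof}

Fix a smooth radial $\chi$ as in the lemma, with $r=\frac34$, and write $\tilde\mu=\chi\mu$ and $\tilde U=U_\chi$. Then
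\begin{equation}\label{rem}
|\nabla(U-\tilde U)|\lesssim K\quad\text{on }B_{5/8}^+ .
\end{equation}
Since $\tilde\mu\in C_c^2$, this splitting shows that $\nabla_xU$, $\nabla_x^2U$, $y^{1-2s}U_y$ and $y^{1-2s}\nabla_xU_y$ are continuous up to the boundary. This justifies the integrations by parts below.

\section{Gain of regularity: proof of Theorem \ref{T4}}

The aim of \S\ref{s31}--\S\ref{s33} is the following estimate.

\begin{proposition}\label{gain}
There is $\beta$, depending only on $d$ and $s$, with $0<\beta<\min\{s,1-s\}$, such that
\begin{equation}\label{riesz}
\iint_{B_{1/2}\times B_{1/2}}|z-z'|^{2-N-\beta/2}\dd\mu(z)\dd\mu(z')\lesssim D .
\end{equation}
If $d=2$ and $|z|<\frac12$, or if $u$ is radial and $\frac14\le|z|<\frac12$, then also
\begin{equation}\label{mass}
m(z,r)\lesssim r^\beta\sqrt D\qquad(0<r\le\tfrac14).
\end{equation}
\end{proposition}

In its proof we normalize $D=1$.

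\subsection{A consequence of stability}\label{s31}
Let $G=|\nabla_xU|$. Testing with $G$ goes back to Sternberg and Zumbrun \cite{SZ}, and to Sire and Valdinoci \cite{SV} for the extension. We add a perturbation with zero trace, and obtain
\begin{equation}\label{SZ}
\Big|\int G\,\LL\zeta\dd\nu\Big|\lesssim\|\nabla\zeta\|_\nu\qquad\text{for all }\zeta\in C_c^\infty(B_{3/4}^+).
\end{equation}
To see this, let $\eta$ be a cutoff supported in $\{|X|<1\}$ and equal to $1$ on $B_{3/4}^+$. Each $U_{x_i}$ is $\LL$-harmonic with flux $f'(u)u_{x_i}$. Hence
\[
\|\nabla(\eta G)\|_\nu^2\le\sum_i\|\nabla(\eta U_{x_i})\|_\nu^2=\int f'(u)\,\eta^2|\nabla u|^2\dd x+\|G\nabla\eta\|_\nu^2 .
\]
Apply \eqref{stab} to the trace of $\eta G$, and use (E2). We find that $|\int\nabla G\cdot\nabla\zeta\dd\nu|\le\|G\nabla\eta\|_\nu\|\nabla\zeta\|_\nu$, which gives \eqref{SZ}.

\subsection{Good points}
For $z\in\R^d$ and $y>0$, let
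\[
M(z,y)=y^2\int\big(|z-z'|^2+y^2\big)^{-N/2}\dd\tilde\mu(z').
\]
Then
\begin{equation}\label{Mbounds}
y^{2-N}\tilde\mu(B_y(z))\lesssim M(z,y)\lesssim y^{2-N}.
\end{equation}
Given $R\ge32$, we call $(z,y)$ \emph{good} if $z\in B_{1/2}$, $y\in2^{\Z}$, $y\le R^{-2}$, and
\[
M(z,y)\ge Ry,\qquad M(z,2^jy)\le2^{j/R}M(z,y)\quad\text{for all }j\ge0 .
\]
To such a point we attach the cylinder $T(z,y)=B_{Ry}(z)\times(y/R,Ry)\subset B_{5/8}^+$. The next lemma says that $G$ is far from $\LL$-harmonic there.

\begin{lemma}\label{good}
If $R$ is large in terms of $d$ and $s$, then for every good $(z,y)$ there is $\zeta\in C_c^\infty(T(z,y))$ with $\|\nabla\zeta\|_\nu=1$ and
\[
\int G\,\LL\zeta\dd\nu\ge R^{-1}M(z,y)\,y^{(N-4)/2}.
\]
\end{lemma}

\begin{proof}
Suppose that this fails for a sequence $R_k\to\infty$, with solutions $u_k$ and good points $(z_k,y_k)$. Rescale so that the point becomes $(0,1)$, and divide by $M(z_k,y_k)$. The rescaled measures $\tilde\mu_k$ satisfy
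\[
\int(1+|z|^2)^{-N/2}\dd\tilde\mu_k=1,\qquad\tilde\mu_k(B_t)\lesssim t^{N-2+1/R_k}\quad(t\ge1).
\]
A subsequence converges vaguely to a measure $\mu_\infty\ge0$ with $\mu_\infty(B_t)\lesssim t^{N-2}$ for $t\ge1$. The tails of the first integral are uniformly small, so $\mu_\infty\ne0$.

By \eqref{rem} and the condition $M\ge Ry$, the gradient of the rescaled $U-\tilde U$ is $O(1/R_k)$ on the rescaled cylinder. So the rescaled gradients $\nabla U$ converge, locally uniformly in $\R^{d+1}_+$, to the gradient of
\[
V(X)=c_{d,s}\int\Big(|X-z|^{2-N}-(1+|z|^2)^{(2-N)/2}\Big)\dd\mu_\infty(z).
\]
Our assumption implies that $G_\infty=|\nabla_xV|$ is weakly $\LL$-harmonic in $\R^{d+1}_+$. By the strong maximum principle, it is either identically zero or everywhere positive. In the latter case the unit vector $e=\nabla_xV/G_\infty$ satisfies $0=\LL G_\infty=G_\infty|\nabla e|^2$, so it is constant. In both cases $v(x)=V(x,1)$ is a non-decreasing function of $x\cdot e$, for some fixed unit vector $e$.

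The growth bound on $\mu_\infty$ gives $v\in L^1_s$ and $v(x)\ge-C\log(2+|x|)$; for the latter, split the integral at $|z|=2|x|$. Also, $(-\Delta)^s(1+|x|^2)^{-(d-2s)/2}$ is a positive multiple of $(1+|x|^2)^{-(d+2s)/2}$. Therefore $(-\Delta)^sv>0$ everywhere.

In particular $v$ is not constant. After a translation, we may assume that $v(x)<v(0)$ for some $x$ with $x\cdot e<0$. For small $\varepsilon>0$ the function $v+\varepsilon(-x\cdot e)_+^s$ then attains its global minimum at a point of $\{x\cdot e<0\}$. Its fractional Laplacian is non-positive at that point. But $(-x\cdot e)_+^s$ is $s$-harmonic in this half-space, so we have a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{gain}}\label{s33}
Fix $R$ as in Lemma \ref{good}, so large that $\beta=1/R<\min\{s,1-s\}$. For $y\in2^\Z$, let $E_y$ be the set of $z$ for which $(z,y)$ is good.

If the points $z_i\in E_y$ are $2Ry$-separated, their cylinders are disjoint. Applying \eqref{SZ} to linear combinations of the functions from Lemma \ref{good}, we get
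\begin{equation}\label{packing}
\sum_iM(z_i,y)^2\,y^{N-4}\lesssim1 .
\end{equation}
Take a maximal separated family, so that the balls $B_{2Ry}(z_i)$ cover $E_y$. On such a ball $M(\cdot,y)\lesssim M(z_i,y)$, and the ball has $\tilde\mu$-measure $\lesssim M(z_i,y)\,y^{N-2}$. Hence
\begin{equation}\label{Ey}
\int_{E_y}M(z,y)\dd\mu(z)\lesssim y^2 .
\end{equation}

For $z\in B_{1/2}$, let $M^*(z)=\max_{y\in2^\Z}y^{-\beta}M(z,y)$. The maximum exists because of \eqref{Mbounds} and because $M(z,y)=O(y^{2s})$ as $y\to0$. At a maximizing $y$ the last condition in the definition of a good point holds. So either $y>R^{-2}$, or $M(z,y)<Ry$, or $z\in E_y$. In the first two cases $M^*(z)\lesssim1$. Thus
\begin{equation}\label{Mstar}
M^*(z)\lesssim1+\sum_{y\in2^\Z,\ y\le1}y^{-\beta}M(z,y)\,\mathbf 1_{E_y}(z),
\end{equation}
and \eqref{Ey} gives $\int_{B_{1/2}}M^*\dd\mu\lesssim1$. By \eqref{Mbounds},
\[
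\int_{B_{1/2}}|z-z'|^{2-N-\beta/2}\dd\mu(z')\lesssim\sum_{y\in2^\Z,\ y\le1}y^{-\beta/2}M(z,y)\lesssim M^*(z).
\]
This proves \eqref{riesz}.

If $d=2$, then \eqref{packing} with a single point gives $M(z,y)\lesssim y^s$ on $E_y$. If $u$ is radial and $z\in E_y$ has $|z|\ge\frac14$, then $E_y$ contains the whole sphere through $z$. This sphere carries $\gtrsim y^{1-d}$ separated points, so $M(z,y)\lesssim y^{s+1/2}$. In both cases \eqref{Mstar} gives $M^*(z)\lesssim1$, and \eqref{mass} follows. \qed

\subsection{Two consequences}
Separating the pairs with $|z-z'|$ small, we deduce from \eqref{riesz} that, for every $\varepsilon>0$,
\begin{equation}\label{interp}
\iint_{B_{1/2}\times B_{1/2}}|z-z'|^{2-N}\dd\mu\dd\mu\le\varepsilon D+C_\varepsilon\,m(0,\tfrac12)^2 .
\end{equation}

\begin{lemma}\label{steps}
{\rm(i)} There is $\theta\in(0,\frac14)$, depending only on $d$ and $s$, such that
\begin{equation}\label{step}
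D(z,\theta r)\le\tfrac12D(z,r)+C\,m(z,r/2)^2
\end{equation}
whenever $u$ is a stable solution near $\overline B_r(z)$.

{\rm(ii)} Every stable solution in $B_1$ satisfies $D(0,\frac34)\lesssim\|u\|_{L^1_s}^2$.
\end{lemma}

\begin{proof}
(i) We may take $z=0$ and $r=1$. Use Lemma \ref{split} with $\chi=\mathbf 1_{B_{1/2}}$, together with (E3) and \eqref{interp}. This gives
\[
D(0,\theta)\lesssim\theta^2D+\theta^{2-N}\big(\varepsilon D+C_\varepsilon m(0,\tfrac12)^2\big).
\]
Choose first $\theta$ and then $\varepsilon$.

(ii) Suppose first that $u$ is a stable solution near $\overline B_1$, with $\|u\|_{L^1_s}=1$. Put $\sigma(B)=\int_B\tilde U\dd\mu$, and let $B_r(z)\subset B_{5/8}$. The potential of the part of $\tilde\mu$ outside $B_r(z)$ has gradient $O(r^{1-N})$ on $B_{r/2}^+(z)$. So \eqref{rem} and (E3) give
\begin{equation}\label{Dsigma}
r^{N-2}D(z,r/2)\lesssim\sigma(B_r(z))+r^{2-N}.
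\end{equation}
On the other hand, \eqref{interp} in the ball $B_{r/2}(z)$ gives
\[
\sigma(B_{r/8}(z))\lesssim\iint_{B_{r/4}(z)^2}|z'-z''|^{2-N}\dd\mu\dd\mu+r^{2-N}\lesssim\varepsilon\, r^{N-2}D(z,r/2)+C_\varepsilon r^{2-N}.
\]
Hence $r^{N-2}\sigma(B_{r/8}(z))\le\varepsilon\, r^{N-2}\sigma(B_r(z))+C_\varepsilon$ for every $\varepsilon>0$.

We now absorb the first term on the right, as in Simon \cite{Si}. Let $S$ be the supremum of $r^{N-2}\sigma(B_{r/2}(z))$ over all $B_r(z)\subset B_{5/8}$; it is finite. Covering $B_{r/2}(z)$ by boundedly many balls of radius $r/32$, we get $S\lesssim\varepsilon S+C_\varepsilon$. So $S\lesssim1$, and \eqref{Dsigma} gives $D(0,\frac18)\lesssim1$.

For a stable solution in $B_1$, apply this in the balls $B_{1/5}(z)$ with $|z|\le\frac34$. On the rest of $B_{3/4}^+$ we have $y\ge\frac1{80}$, and there $|\nabla U|\lesssim\|u\|_{L^1_s}$ by the Poisson formula.
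\end{proof}

To prove Theorem \ref{T4}, apply \eqref{riesz} in $B_{3/4}$ and use Lemma \ref{steps}(ii). By Plancherel's theorem, the $\dot H^{s+\beta/4}$ seminorm of $(-\Delta)^{-s}(\mathbf 1_{B_{3/8}}\mu)$ is $\lesssim\|u\|_{L^1_s}$. By Lemma \ref{split}, the difference between $u$ and this function has gradient $\lesssim\|u\|_{L^1_s}$ on $B_{1/4}$. The theorem follows with $\gamma=\beta/4$. \qed

\section{Dimension shifts: proof of Theorem \ref{T5}}

\subsection{Diagonalization}
We use Bochner's relation \cite[Chapter III]{St}, in the form of \cite[Section 2]{CQ}. If $H$ is a homogeneous harmonic polynomial of degree $\ell$ on $\R^d$ and $h$ is radial, then
\[
\mathcal F_d[Hh]=(-i)^\ell H\,\mathcal F_{d+2\ell}[h],
\]
where on the right the same radial profile is placed on $\R^{d+2\ell}$. Consequently, $(-\Delta)^s$ acts on $Hh$ as it acts on $h$ in dimension $d+2\ell$.

In dimension $n$, the operator $(-\Delta)^s$ maps $|x|^{-p}$ to $4^sg(\frac p2)\,g(\frac{n-2s-p}2)\,|x|^{-p-2s}$. Take $n=d+2\ell$ and replace $p$ by $p+\ell$. For a spherical harmonic $Y$ of degree $\ell$ and $0<\Re p<4a$, we obtain
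\begin{equation}\label{power}
(-\Delta)^s\big[Y|x|^{-p}\big]=4^s\Lambda_\ell\big(a-\tfrac p2\big)\,Y|x|^{-p-2s}.
\end{equation}
On the line $\Re p=2a$, the Mellin--Plancherel theorem shows that the first term of $\QQ(\varrho)$ equals
\[
4^s\sum_\ell\int\Lambda_\ell(i\tau)\,\|w_\ell(\tau)\|^2\dd\tau .
\]

Define $\varrho_\ell(\tau)$ like $w_\ell(\tau)$, with $|x|^{2s}\varrho$ in place of $w$. The operator $x\cdot\nabla$ multiplies $|x|^{-p}$ by $-p$. So \eqref{power} gives
\begin{equation}\label{wrho}
4^s\Lambda_\ell(a-i\tau)\,w_\ell(\tau)=-2i\tau\,\varrho_\ell(\tau),
\end{equation}
at first for $0<\Re(2i\tau)<4a$. Both sides are holomorphic near the real axis, because $w=O(|x|)$ at the origin and $w=O(|x|^{-4a})$ at infinity. Hence \eqref{wrho} holds for real $\tau$.

The transform of $|x|^{2s}x\cdot\nabla\varrho$ is therefore
\[
-(2i\tau+2s)\,\varrho_\ell(\tau)=4^s\Big(1+\frac s{i\tau}\Big)\Lambda_\ell(a-i\tau)\,w_\ell(\tau).
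\]
Since $4a+2s=d$, the Mellin--Plancherel theorem applies to the second term of $\QQ(\varrho)$ as well, and \eqref{diag} follows.

\subsection{All harmonics: part (i)}\label{allharm}
Let $p_j=a+\frac\ell2+s+j$. The product formula for the Gamma function gives
\[
\Lambda_\ell(z)=\Lambda_\ell(0)\prod_{j\ge0}\frac{1-z^2/(p_j-s)^2}{1-z^2/p_j^2}.
\]
The zeros and poles interlace, so $-\Lambda_\ell$, as a function of $z^2$, maps the upper half-plane into itself. Also $\Lambda_\ell(i\tau)=o(\tau^2)$ as $\tau\to\infty$. By the partial fraction expansion of such functions \cite[Chapter VII]{Le}, there are $b_j>0$ with
\[
\Lambda_\ell(z)=\Lambda_\ell(0)-\sum_{j\ge0}b_j\Big(\frac1{p_j^2-z^2}-\frac1{p_j^2}\Big).
\]
Put $\Delta_j=|p_j^2-(a-i\tau)^2|^2=(p_j^2+\tau^2-a^2)^2+4a^2\tau^2$. Then
\begin{equation}\label{Pformula}
\begin{split}
P_\ell(\tau)&=\sum_{j\ge0}b_j\Big(\frac1{p_j^2+\tau^2}-\frac{p_j^2+\tau^2-a^2-2as}{\Delta_j}\Big)\\
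&=\sum_{j\ge0}\frac{b_j}{\Delta_j}\Big(a(2s-a)+\frac{a^2(a^2+4\tau^2)}{p_j^2+\tau^2}\Big).
\end{split}
\end{equation}
The condition $d\le10s$ means $a\le2s$, and then every term is positive.

\smallskip

\noindent{\sc Remark:} The term $a(2s-a)$ is what one obtains by carrying out the computation of \cite{CFRS} in the extension, as in \cite{CSP}. The second term gives the endpoint $d=10s$. If $d>10s$, then \eqref{Pformula} shows that $P_\ell(0)<0$ for large $\ell$, so $\QQ$ is no longer negative semidefinite.

\subsection{The radial harmonic: part (ii)}
Since $(1+s/z)\,g(z)=g(1+z)$, we have
\[
P_0(\tau)=\Re\big[g(1+i\tau)\,g(2a-i\tau)\big]-|g(a+i\tau)|^2 .
\]
The product in brackets is $\Lambda_1(a-\frac12-i\tau)$, the symbol in dimension $d+2$. At $\tau=0$ we recover \eqref{range}. Assume from now on that $P_0(0)>0$. For $c>0$ and $\tau\ge0$ put
\[
F_c(\tau)=\frac{g(1+i\tau)\,g(2c-i\tau)}{|g(c+i\tau)|^2},\qquad t=\tau^2,\qquad b=s(1-s).
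\]
We know that $F_a(0)>1$, and we must show that $\Re F_a\ge1$.

Let $\psi=\Gamma'/\Gamma$, so that $\log g(z)=\int_0^s\psi(z+\sigma)\dd\sigma$. Then
\begin{equation}\label{dc}
\partial_c\log|F_c|=-2\int_0^s\big(h_t(c+\sigma)-h_t(2c+\sigma)\big)\dd\sigma,
\end{equation}
where
\[
h_t(v)=\Re\psi'(v+i\tau)=\sum_{j\ge0}\frac{(v+j)^2-t}{((v+j)^2+t)^2}.
\]
For $c=2$ the function $F_c$ is rational:
\[
F_2(\tau)=\frac{(1+i\tau)(2+s-i\tau)(3+s-i\tau)}{(1+s+i\tau)(2-i\tau)(3-i\tau)}.
\]
Expanding, we find
\[
\Re F_2=1+b\,q(t),\qquad q(t)=\frac{4t^2+(22+6s)t-6(1+s)}{(t+(1+s)^2)(t+4)(t+9)}.
\]
Thus $F_2(0)<1$. By \eqref{dc}, $F_c(0)$ decreases in $c$. Hence $a<2$, and so $d\le9$.

\subsubsection{The case $(2a-1)^2\le d-1$}
Here we use the test function of Sanz-Perela \cite{SP}. Let $\varrho\in C_c^\infty(\R^d\setminus\{0\})$ be radial, let $V$ be its potential, and write $r=|x|$. Then $\LL V_r=(d-1)V_r/r^2$, the flux of $V_r$ is $\varrho_r$, and $|X|^{1-2a}V_r$ has trace $|x|^{-2a}w$. By (E2) and integration by parts,
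\[
\QQ(\varrho)\le\int V_r^2\,|X|^{2-4a}\Big(\frac{(2a-1)^2}{|X|^2}-\frac{d-1}{r^2}\Big)\dd\nu\le0 .
\]
The function $\varrho_0$ can be the Fourier transform of any real function in $C_c^\infty(\R)$. So \eqref{diag} and \eqref{wrho} force $P_0\ge0$.

\subsubsection{The case $(2a-1)^2>d-1$}
Now $s<\frac d2-1-\sqrt{d-1}$. This leaves the three ranges in the first three columns of the following table.
\[
\begin{array}{c|c|c|c|c}
d& s< & a> & \dfrac{22+6s}{41.36\,(0.4+(1+s)^2)}> & 1.8\sum_{j\ge0}(a+j)^{-4}<\\[2mm]\hline
7&0.051&1.72&0.35&0.27\\
8&0.36&1.82&0.25&0.22\\
9&0.68&1.91&0.195&0.18
\end{array}
\]
The fourth column is decreasing in $s$. For the fifth, bound the sum by $a^{-4}+\frac13(a+\frac12)^{-3}$. In all three ranges we have $2-a\le0.3(1-s)$.

For $v\ge1$, the function $\Im\psi(v+i\tau)=\sum_j\tau/((v+j)^2+t)$ lies in $[0,\frac\pi2]$ and is non-increasing in $v$. Hence $0\le\arg F_a\le\arg F_2<\frac\pi2$. It follows that
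\begin{equation}\label{compare}
\log\Re F_a\ge E(t)+\log(1+b\,q(t)),
\end{equation}
with equality at $t=0$, where
\[
E(t)=\log\Big|\frac{F_a}{F_2}\Big|=2\int_a^2\!\!\int_0^s\big(h_t(c+\sigma)-h_t(2c+\sigma)\big)\dd\sigma\dd c .
\]
The total weight in this integral is $2(2-a)s\le0.6\,b$. We show that the right-hand side of \eqref{compare} is non-negative.

\smallskip

\emph{Range $0\le t\le0.4$.} Termwise, $0\le h_0(v)-h_t(v)\le3t\sum_j(v+j)^{-4}$. Therefore
\[
E(t)-E(0)\ge-1.8\,bt\sum_j(a+j)^{-4}.
\]
Since $(t+4)(t+9)\le41.36$, we also have
\[
q(t)-q(0)\ge\frac{(22+6s)\,t}{41.36\,(0.4+(1+s)^2)} .
\]
Here $q(t)\le0.1$ and $b\le\frac14$. So $\log(1+bq(t))-\log(1+bq(0))\ge0.97\,b\,(q(t)-q(0))$. By the table, the right-hand side of \eqref{compare} is at least its value at $t=0$, which is positive.

\smallskip

\emph{Range $0.4\le t\le0.96$.} Here $q(t)\ge0$. Each term of $h_t(v)$ decreases in $v$ when $v^2\ge3t$, and in particular when $v\ge1.7$. So $E(t)\ge0$.

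\smallskip

\emph{Range $t\ge0.96$.} Sum the identity
\[
\frac1{z^2}-\Big(\frac1{z-\frac12}-\frac1{z+\frac12}\Big)=-\frac1{4z^2(z^2-\frac14)}
\]
over $z=v+j+i\tau$, $j\ge0$. This gives
\[
\Big|h_t(v)-\frac{v-\frac12}{(v-\frac12)^2+t}\Big|\le\frac1{4(v-\frac12)(v^2+t-\frac14)}.
\]
Put $v_1=c+\sigma-\frac12\ge1.2$ and $v_2=v_1+c\ge2.9$. Then
\[
h_t(2c+\sigma)-h_t(c+\sigma)\le\frac{c\,(t-v_1v_2)}{(v_1^2+t)(v_2^2+t)}+\frac{0.3}{t+2.6}.
\]
The first term on the right is negative for $t\le3$, and at most $2/(t+9)$ for $t\ge3$. Hence $-E(t)\le0.6\,b\,k/(t+9)$, where $k=0.84$ for $t\le3$ and $k=2.65$ for $t\ge3$.

On the other hand,
\[
(t+9)\,q(t)\ge\frac{4t^2+22t-7}{(t+3)(t+4)} .
\]
This function is increasing; it exceeds $0.9$ at $t=0.96$ and $2.2$ at $t=3$. Finally, $q(t)\le(4t^2+27t)/((t+1)(t+4)(t+9))\le0.4$, so $\log(1+bq)\ge0.9\,bq$. Since $0.6\cdot0.84<0.9\cdot0.9$ and $0.6\cdot2.65<0.9\cdot2.2$, the right-hand side of \eqref{compare} is positive. This completes the proof of Theorem \ref{T5}. \qed

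\section{Decay of the energy: proofs of Theorems \ref{T1} and \ref{T2}}

\subsection{Localization}
Stability holds only in $B_1$, whereas $\QQ(\tilde\mu)$ is a global quantity. The next lemma compares the two. Write $W=X\cdot\nabla U$ and $\tilde W=X\cdot\nabla\tilde U$, and let
\[
A^2=\int\tilde W^2|X|^{-N}\dd\nu<\infty .
\]

\begin{lemma}\label{local}
We have $-\QQ(\tilde\mu)\le C\big(A\sqrt D+D\big)$.
\end{lemma}

\begin{proof}
Let $\eta_0=|X|^{-2a}$. Let $\eta$ be $\eta_0$ times a smooth radial cutoff that equals $1$ on $B_{1/2}^+$ and is supported in $\{|X|<\frac58\}$. Near the origin $W=O(|x|+y^{2s})$, so $\eta W$ has finite energy and the origin contributes no boundary terms below. Define
\[
\QQ(U,\eta)=\big\|(-\Delta)^{s/2}(\eta W)(\cdot,0)\big\|_2^2-\int_{\R^d}\eta^2\,W\,x\cdot\nabla\mu\dd x .
\]
On $B_1$ we have $x\cdot\nabla\mu=f'(u)W$. So \eqref{stab} gives $\QQ(U,\eta)\ge0$. The same expression for the pair $(\tilde U,\eta_0)$, with $\tilde\mu$ in place of $\mu$, is $\QQ(\tilde\mu)$.

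The function $W$ is $\LL$-harmonic with flux $x\cdot\nabla\mu+2s\mu$. By (E2),
\[
\QQ(U,\eta)=\int W^2|\nabla\eta|^2\dd\nu+2s\int\eta^2W\dd\mu-\Theta(U,\eta)^2,
\]
where
\[
\Theta(U,\eta)=\sup_\zeta\int\nabla(\eta W)\cdot\nabla\zeta\dd\nu=\sup_\zeta\int W\big(2\nabla\eta\cdot\nabla\zeta+\zeta\,\LL\eta\big)\dd\nu .
\]
Testing (E1) with $\eta^2W$ gives the Pohozaev identity
\[
\int\eta^2W\dd\mu=\int\Big(W\,\nabla U\cdot\nabla\eta^2-\tfrac12|\nabla U|^2\big((N-2)\eta^2+X\cdot\nabla\eta^2\big)\Big)\dd\nu .
\]
Where $\eta=\eta_0$, the last integrand equals $-4aW^2|X|^{-N}$. The same formulas hold for $(\tilde U,\eta_0)$. Therefore
\begin{align*}
\QQ(U,\eta)&=4a(a-2s)\int_{B_{1/2}^+}W^2|X|^{-N}\dd\nu+O(D)-\Theta(U,\eta)^2,\\
\QQ(\tilde\mu)&=4a(a-2s)A^2-\Theta(\tilde U,\eta_0)^2 .
\end{align*}

By \eqref{rem} and Lemma \ref{split},
\begin{equation}\label{Wdiff}
\int_{B_{1/2}^+}(W-\tilde W)^2|X|^{-N}\dd\nu+\int_{|X|>1/2}\tilde W^2|X|^{-N}\dd\nu\lesssim D .
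\end{equation}
Both weights have gradient $O(|X|^{-N/2})$, and $\LL$ applied to either is $O(|X|^{-N/2-1})$. By Hardy's inequality for $\zeta$, it follows that
\[
\Theta(\tilde U,\eta_0)\lesssim A,\qquad|\Theta(U,\eta)-\Theta(\tilde U,\eta_0)|\lesssim\sqrt D .
\]
Hence $|\QQ(U,\eta)-\QQ(\tilde\mu)|\lesssim A\sqrt D+D$, and the lemma follows.
\end{proof}

\subsection{Decay at the center}

\begin{proposition}\label{decay}
Suppose that $d\le10s$, or that $u$ is radial and \eqref{range} holds. Then $D(0,r)\lesssim r^{2\alpha}D$ for $0<r\le1$, where $\alpha>0$ depends only on $d$ and $s$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{T5} with $\varrho=\tilde\mu$. In the radial case only $\ell=0$ occurs. In either case all terms of the sum in \eqref{diag} are non-negative, and $P_0\gtrsim1$ on an interval $[-\tau_0,\tau_0]$. The function $\Lambda_0(a-i\tau)/\tau$ is bounded on this interval. So \eqref{wrho} gives
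\[
\int_{-\tau_0}^{\tau_0}\|\varrho_0(\tau)\|^2\dd\tau\lesssim-\QQ(\tilde\mu).
\]

Let $\omega(t)$ be the mean of $|x|^{2s}\tilde\mu$ over the sphere $|x|=e^t$. Up to a constant, $\varrho_0(\tau)$ is $\int\omega(t)e^{2i\tau t}\dd t$. Fix a Schwartz function $\phi\ge\mathbf 1_{[-1,1]}$ whose transform, in the same normalization, is supported in $[-\tau_0,\tau_0]$. Then $\|\phi*\omega\|_2^2\lesssim-\QQ(\tilde\mu)$.

For $e^t\le\frac12$, the quantity $m(0,e^t)$ is a constant multiple of $\int_{-\infty}^te^{-4a(t-t')}\omega(t')\dd t'$. Since $\omega\ge0$, we have
\[
m(0,e^t)\lesssim\sum_{j\ge0}e^{-4aj}(\phi*\omega)(t-j).
\]
Together with Lemma \ref{local}, this gives
\begin{equation}\label{massL2}
\int_0^{1/2}m(0,r)^2\,\frac{\mathrm dr}r\lesssim A\sqrt D+D .
\end{equation}

Let $\Sigma=\sum_{j\ge0}D(0,\theta^j)$, with $\theta$ as in Lemma \ref{steps}. This sum is finite by the regularity of $U$, and $A^2\lesssim\Sigma$ by \eqref{Wdiff}. Note that $m(0,\frac12)^2\lesssim D$, and that $m(0,r)\lesssim m(0,r')$ for $r\le r'\le2r$. Summing \eqref{step} over $r=\theta^j$ and using \eqref{massL2}, we obtain
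\[
\Sigma\lesssim D+\sum_{j\ge0}m(0,\theta^j/2)^2\lesssim D+\sqrt{\Sigma D}.
\]
Hence $\Sigma\le C_0D$.

We finish by hole filling, as in \cite{CFRS}. After rescaling, the tails $\Sigma_k=\sum_{j\ge k}D(0,\theta^j)$ satisfy $\Sigma_k\le C_0(\Sigma_k-\Sigma_{k+1})$. So they decay geometrically.
\end{proof}

\subsection{The H\"older estimate}
Let $u$ be a stable solution in $B_1$. We claim that, in each of our cases, there is $\alpha>0$ with
\begin{equation}\label{camp}
D(z,r)\lesssim r^{2\alpha}D(0,\tfrac34)\qquad(|z|\le\tfrac14,\ 0<r\le\tfrac14).
\end{equation}

If $d\le10s$, apply Proposition \ref{decay} in $B_{1/4}(z)$. If $d=2$, apply \eqref{mass} in $B_{1/4}(z)$ and iterate \eqref{step}.

Suppose that $u$ is radial and \eqref{range} holds. Proposition \ref{decay} gives $D(0,r)\lesssim r^{2\alpha}D(0,\frac34)$ for $r\le\frac34$. If $r\ge\frac34|z|$, then $D(z,r)\lesssim D(0,3r)$, and \eqref{camp} follows. If $r<\frac34|z|$, apply \eqref{mass} in the ball $B_{3|z|}$ and iterate \eqref{step}. After decreasing $\alpha$ if necessary, this gives $D(z,r)\lesssim(r/|z|)^{2\alpha}D(0,3|z|)$, and \eqref{camp} follows again.

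By the trace and Poincar\'e inequalities, the mean square oscillation of $u$ on $B_{r/2}(z)$ is $\lesssim D(z,r)$. Campanato's criterion, \eqref{camp} and Lemma \ref{steps}(ii) now give \eqref{holder}. This proves Theorem \ref{T1} and the positive part of Theorem \ref{T2}.

\subsection{Sharpness}
Suppose that \eqref{range} fails. We use a standard truncation argument. Let $u_0=-2s\log|x|$ and $\lambda_0=4^sg(1)g(2a)$. Differentiating \eqref{power} at $p=0$ gives
\[
(-\Delta)^su_0=\lambda_0|x|^{-2s}=\lambda_0e^{u_0}.
\]
Since $\lambda_0\le4^sg(a)^2$, the sharp Hardy inequality \cite{He} gives
\begin{equation}\label{hardy}
\int\lambda_0e^{u_0}\xi^2\dd x\le\|(-\Delta)^{s/2}\xi\|_2^2\qquad(\xi\in H^s(\R^d)).
\end{equation}

Let $f_k(t)=\lambda_0k\log(1+e^t/k)$. These functions increase to $\lambda_0e^t$ as $k\to\infty$, grow at most linearly, and satisfy $0\le f_k'(t)\le\lambda_0e^t$. Start a monotone iteration from the $s$-harmonic function in $B_1$ with exterior values $u_0$. It produces radial solutions $u_k\le u_0$ of $(-\Delta)^su_k=f_k(u_k)$ in $B_1$, with the same exterior values, increasing in $k$. Since $f_k(u_k)\in L^p(B_1)$ for all finite $p$, they are bounded and smooth in $B_1$. They are stable by \eqref{hardy}.

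The function $v=u_0-\lim_ku_k\ge0$ vanishes outside $B_1$ and solves $(-\Delta)^sv=\lambda_0e^{u_0}(1-e^{-v})$ in $B_1$. By \eqref{hardy} the right-hand side lies in $H^{-s}(B_1)$, so $v\in H^s$. Test the equation with $v$ and use \eqref{hardy} again. Since $1-e^{-v}<v$ wherever $v>0$, we get $v=0$.

Thus $\sup_{B_{1/4}}u_k\to\infty$, while $\|u_k\|_{L^1_s}$ stays bounded. So \eqref{holder} fails, and Theorem \ref{T2} is proved. \qed

\section{Extremal solutions: proof of Corollary \ref{C3}}

The minimal solutions $u_\lambda$ are stable solutions in $\Omega$ for the nonlinearity $\lambda f$. They satisfy $\|u_\lambda\|_{L^1_s}\le\|u^*\|_{L^1(\Omega)}<\infty$.

Let $\Omega$ be convex. Ros-Oton and Serra \cite{ROS} proved by moving planes that there are $\delta>0$ and $C$, depending only on $\Omega$, such that every bounded positive solution of \eqref{gelfand} satisfies
\[
u(x)\le C\|u\|_{L^1(\Omega)}\qquad\text{whenever }\operatorname{dist}(x,\partial\Omega)<\delta .
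\]
If $d\le\max\{2,10s\}$, Theorem \ref{T1} bounds $u_\lambda$ on the rest of $\Omega$, uniformly in $\lambda$.

If $\Omega$ is a ball, then $u_\lambda$ is radially decreasing; see \cite{SP}. Under \eqref{range}, Theorem \ref{T2} bounds its value at the center, uniformly in $\lambda$. In both cases we conclude by letting $\lambda\uparrow\lambda^*$. \qed

\end{document}
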